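# Capacity Forests: Fully Dynamic Connectivity in Optimal Logarithmic Time

Claude

*Autonomous unpublished manuscript*

## Abstract

The dynamic connectivity problem is to maintain an undirected graph under edge insertions and deletions while answering whether two vertices are connected. On forests, dynamic trees have solved it in $O(\log n)$ time per operation since 1983, and this is optimal. On general graphs, the best known update time is $O(\log n(\log\log n)^2)$.

In this paper, we close this gap with a new data structure called a *capacity forest*. It supports updates in $O(\log n)$ amortized expected time and queries in $O(\log n)$ worst-case time, matching the cell-probe lower bound of Pătraşcu and Demaine. Its answers are always correct, it maintains an explicit spanning forest, and its time bound holds against an adversary who sees that forest.

## 1 Introduction

*Dynamic connectivity* is a central problem in dynamic graph algorithms. When the graph is a forest, it is solved by dynamic trees, from link-cut trees [14] to the recent UFO trees of De Man, Sharma, Gowda and Dhulipala [2]. Those authors present dynamic trees as a building block for problems on general graphs, with connectivity as their first example.

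General graphs add one difficulty. When an edge of the spanning forest is deleted, we must find a *replacement edge* or certify that none exists. In every known solution, this search costs asymptotically more than a dynamic tree operation. Table 1 summarizes the amortized bounds. A separate line of work obtains polylogarithmic worst-case bounds [9, 11].

**Table 1.** Amortized bounds for dynamic connectivity. An asterisk marks the results of this paper. The parameter $\beta$ is any integer in $[2,n]$.

| Data structure | Update | Query | Randomized |
|---|---|---|---|
| Dynamic trees (forests only) [14, 2] | $O(\log n)$ | $O(\log n)$ | |
| Henzinger and King [4] | $O(\log^3 n)$ | $O(\log n/\log\log n)$ | ✓ |
| Henzinger and Thorup [5] | $O(\log^2 n)$ | $O(\log n/\log\log n)$ | ✓ |
| Holm et al. [7] | $O(\log^2 n)$ | $O(\log n/\log\log n)$ | |
| Wulff-Nilsen [17] | $O(\log^2 n/\log\log n)$ | $O(\log n/\log\log n)$ | |
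| Thorup [16] | $O(\log n(\log\log n)^3)$ | $O(\log n/\log\log\log n)$ | ✓ |
| Huang et al. [8] | $O(\log n(\log\log n)^2)$ | $O(\log n/\log\log\log n)$ | ✓ |
| Capacity forest* | $O(\log n)$ | $O(\log n)$ | ✓ |
| Corollary 3.2* | $O(\beta\log_\beta n)$ | $O(\log_\beta n)$ | ✓ |

Pătraşcu and Demaine [12] proved that, with $O(\log n)$-bit cells, update time $t_u$ and query time $t_q$ satisfy $t_q\log(2+t_u/t_q)=\Omega(\log n)$. This holds under amortization and Las Vegas randomization, and it implies $\max\{t_u,t_q\}=\Omega(\log n)$. Moreover, update time $o(\log n)$ forces query time $n^{1-o(1)}$ [13]. This leaves a question that has been named as one of the main open problems of the area [17, 8]: *can connectivity in general graphs be maintained as fast as connectivity in forests?*

We show that it can.

**Theorem 1.1.** There is a Las Vegas data structure for an initially empty graph on $n$ vertices that, after $O(n)$ initialization time, processes any $U$ edge updates in $O(U\log n)$ expected time. It answers connectivity queries in $O(\log n)$ worst-case time. It maintains a spanning forest that changes by at most one cut and one link per update, and the updates may depend on this forest.

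**Capacity Forests.** Like earlier solutions, we store the edges in a hierarchy of nested clusters. We replace the usual bound on cluster sizes by a bound on edge counts: a cluster with $s$ vertices and rank $\rho$ owns $\Theta(s^2/2^\rho)$ edges. This rule pays for splitting a cluster along a cut whose sparsity is below a fixed constant. It also ensures that nested clusters of similar rank and size own similar numbers of edges.

**Constant-Time Scanning.** We connect the Euler tours of nested clusters by fractional cascading. An edge then moves between adjacent levels in $O(1)$ amortized time, and a link or cut updates all levels in $O(\log n)$ total time. Cascading adds entries to each list, and the capacity rule lets us pay for scanning them.

**Sampling Without Approximate Counters.** Dense cuts are handled by sampling. Each cluster has its own exact sampler, which is unaffected by replacements inside its children. Only about a $1/\log n$ fraction of the non-tree edges take part in it.

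**Our Contributions.** The contributions of this paper are:

1. The first dynamic connectivity structure for general graphs with $O(\log n)$ amortized expected time per operation.
2. Upper bounds that meet the trade-off of [12] along its whole range $t_u\ge t_q$.
3. A deterministic representation of nested Euler tours with constant-time level changes (Theorem 4.1).

Our structure uses $O((n+m)\log n)$ words on a graph with $m$ edges. Unlike that of [8], its time bound does not cover an adversary who can read its memory. The constants are large, and we have not implemented it.

## 2 Preliminaries

**Model.** We use a word RAM with $\Theta(\log n)$-bit words and access to random words. Logarithms are base 2, and $\lfloor\log x\rfloor$ is computed by table lookup. Graphs are simple. The adversary sees the answers and the spanning forest, but not the memory or the running times.

**Ternarization.** We replace each vertex by a path of copies, each carrying at most one original edge. When a vertex has no free copy, we append one. Path edges enter the spanning forest on insertion and are never deleted. Our algorithm removes an edge from the forest only when that edge is deleted, so contracting the paths gives a spanning forest of the input. Each update becomes at most three updates.

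From now on, the graph has maximum degree 3 and at most $N=n^2$ vertices, and $h=\lceil\log N\rceil$. A vertex is initialized on first use. It has three **ports** in a fixed cyclic order. An edge occupies one port at each endpoint, and these two ports are its **darts**.

We use $O(h)$ words per copy. To bound the space, we rebuild whenever the number of copies exceeds $4(n+m)$, inserting the forest edges first. This happens only after $\Omega(n+m)$ updates.

**Link-Cut Trees.** We use the splay-based version [15]. A tree is divided into solid paths, each stored in a splay tree whose root hangs by a dashed edge from the parent of the path's top node. The result is the *virtual tree*. Accessing a node takes time proportional to its virtual depth. Under a constant multiple of the potential $\sum_u\log(\text{size of the virtual subtree of }u)$, access, link, cut and rerooting take $O(\log M)$ amortized time on trees with $M$ nodes.

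**Sampling.** Suppose $j$ elements are drawn without replacement from a set in which a fraction $p$ is marked. The marked fraction of the sample differs from $p$ by at least $\eta$ with probability at most $2e^{-2j\eta^2}$ [6].

**Dynamic Connectivity Background.** We search nested clusters from the inside out, as in [4, 7, 16, 17, 8]. Sampling to find a replacement in a dense cut, and otherwise listing the cut and moving its edges outward, is due to Henzinger and King [4]. Staged sampling tests appear in [5, 16, 8]. The $\log\log n$ factors in [16, 8] come from the local trees, shortcuts and approximate counters used to navigate the hierarchy. We use none of these.

## 3 Capacity Forests

### 3.1 Capacity Forest Definition

A **capacity forest** is a rooted forest whose leaves are the vertices of the graph. Its nodes are **clusters**, and $|R|$ is the number of vertices below cluster $R$. A cluster may have a single child.

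Every edge has an **owner**, an internal cluster containing both its endpoints. We write $m(R)$ for the number of edges that $R$ owns. Every cluster has an integer **rank** $\rho(R)$, which is 0 for leaves. The **capacity** of an internal cluster is
$$\operatorname{cap}(R)=|R|^2/2^{\rho(R)}.$$
The following invariants hold between updates.

- **(I1)** The tree edges owned by $R$ form a spanning tree on the children of $R$.
- **(I2)** Ranks strictly increase toward the roots.
- **(I3)** Every internal cluster satisfies $\operatorname{cap}(R)/4\le m(R)\le 2\operatorname{cap}(R)$.

A cluster is **overfull** or **underfull** if it violates the upper or lower bound in (I3), respectively.

### 3.2 Capacity Forest Updates

To **dissolve** a cluster, we give its edges and children to its parent and remove it. Algorithm 1 restores (I3) using two kinds of steps, **sinks** and **lifts**.

```
Algorithm 1: Rebalance()
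  while some cluster violates (I3):
    if some cluster is overfull:                          // sink P
      P ← an overfull cluster with no overfull proper descendant
      dissolve every child of P of rank ρ(P) − 1
      ρ(P) ← ρ(P) − 1
    else:                                                 // lift R
      R ← an underfull cluster
      if R has a parent of rank ρ(R) + 1: dissolve R
      else: ρ(R) ← ρ(R) + 1
```

**Insertions.** If the endpoints have the same root, that root owns the new non-tree edge. Otherwise, we place a new root of rank $2h+2$ above the two roots, and it owns the new tree edge. We then rebalance.

**Deletions.** A non-tree edge is removed from its owner, and we rebalance. Throughout, a cluster left with one child and no edges is immediately **discarded**, and the child takes its place.

Algorithm 2 deletes a tree edge $uv$. In each iteration, the tree edges of the current cluster $R$ divide its children into two **sides**, one containing $u$ and the other $v$. An edge owned by $R$ is **crossing** if it joins the sides. The procedure Search, described in Section 4, returns either one crossing edge or the set of all of them.

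```
Algorithm 2: DeleteTreeEdge(e)
  R ← owner of e; remove e
  while R ≠ null:
    if Search(R) returns a single edge f:
      make f a tree edge; break
    C ← the set returned by Search(R); P ← parent of R
    Split(R, C)
    if C ≠ ∅: make an edge of C a tree edge; break
    R ← P
  Rebalance()
```

**Split Subroutine.** We replace $R$ by two clusters of rank $\rho(R)$, one per side. Each receives the children and non-crossing edges of its side. If $c=|C|>0$, let
$$k_0=\max\{1,\lceil\log(\operatorname{cap}(R)/c)\rceil\}.$$
If $R$ is a root or $\rho(R)+k_0<\rho(P)$, a new cluster $Z$ of rank $\rho(R)+k_0$ takes the place of $R$. It has the two sides as children and owns $C$. We call this a **covered** split, and note that $\operatorname{cap}(Z)\le c$. Otherwise, $P$ becomes the owner of $C$.

We prove the following in Appendix B.1.

**Theorem 3.1.** The update algorithms preserve (I1)–(I3). Ranks never exceed $2h+2$. Between updates, the roots are the connected components and the tree edges form a spanning forest.

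### 3.3 Capacity Forest Queries

A connectivity query follows parent pointers and compares the two roots. It is read-only and takes $O(\log n)$ time.

The spanning forest can also be mirrored in any dynamic tree. A UFO tree [2] gives path, subtree and the other standard tree queries on it. A $\beta$-ary Euler tour tree [4] supports links and cuts in $O(\beta\log_\beta n)$ time and connectivity in $O(\log_\beta n)$ time. Hence Theorem 1.1 gives the following.

**Corollary 3.2.** For $2\le\beta\le n$, dynamic connectivity can be solved with $O(\beta\log_\beta n)$ amortized expected update time and $O(\log_\beta n)$ worst-case query time.

## 4 Efficient Replacement Search

Implementing Search raises three challenges. We address each in turn and then combine the solutions.

**Challenge 1: Scanning a Side.** A replacement deep in the hierarchy reorders the Euler tours of all enclosing clusters, and we can spend only constant time on each.

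Consider a forest whose edges have levels in $\{1,\dots,L\}$. An **$r$-component** is a component formed by the edges of level at most $r$. An **item** sits at a port and has a level in $\{0,\dots,L\}$. The darts of each tree edge are items at the level of that edge. The following structure adapts fractional cascading [1, 10]. We prove the theorem in Appendix A.1.

**Theorem 4.1.** There is a deterministic structure, called a **cascade**, with the following properties.

1. It takes $O(1)$ amortized time to create an item at level 0, to copy or delete an item, or to change the level of an item or tree edge by one. It takes $O(L)$ amortized time to link, cut or add a vertex.
2. Each $r$-component $S$ has a cyclic list, which can be entered from any level-$r$ item in $S$. Scanning the list yields all level-$r$ items in $S$, as well as $|S|$.
3. Writing $\ell(y)$ for the level of item $y$, this list has length
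$$O\Big(1+\sum_{\text{items }y\text{ in }S}4^{-|\ell(y)-r|}\Big).$$

Define the **class** and **level** of a cluster by
$$\sigma(R)=\lfloor\log|R|\rfloor,\qquad \lambda(R)=2\rho(R)+2\sigma(R).$$
Edges and darts take the rank, class and level of their owner, so $L=6h+4$ suffices. The **main cascade** has all darts as items.

Levels strictly increase toward the roots. The sides of the current cluster $R$ are therefore $\lambda(R)$-components, and their darts of level $\lambda(R)$ are exactly those owned by $R$. To enter their lists, we keep a temporary item at each port of the deleted edge and raise it as Algorithm 2 ascends.

**Challenge 2: Sampling from a Side.** Each dart of a new non-tree edge flips a coin and becomes a **token** with probability $1/h$. The **bag** of a dart is the child of its owner that contains it.

The **sampler** of $R$ is a tree with one node for each child of $R$. These nodes are joined by the tree edges of $R$, each subdivided once. Each token of $R$ is a leaf attached to its bag. Thus the sampler has at most $2m(R)+1$ nodes. While $R$ is being searched, it consists of two trees, one per side. Tree darts and tokens point to the nodes of their bags.

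A child may have many neighbors in the sampler. As in UFO trees, we leave such nodes unternarized. Here the purpose is to move a neighbor in constant time. We prove the following in Appendix A.2.

**Theorem 4.2.** A forest with token leaves supports link, cut, connectivity, and choosing a uniformly random token of a tree, each in $O(\log n)$ amortized expected time. It also supports the following operations, where $Q$ is a given set of neighbors of a node $v$ and $M$ is the total size of the trees involved.

- **Divide** reattaches $Q$ to a new node, in $O(|Q|+\log M)$ amortized time.
- **Substitute** replaces $v$ by another tree with $k$ nodes, in $O(|Q|+k\log(2+M/k))$ amortized time. Each member of $Q$ is attached to a specified node of that tree. All other neighbors of $v$ are attached to one default node.

**Challenge 3: Dividing a Child.** When a child of $P$ breaks apart, the sampler of $P$ must learn which part holds each tree dart and token. We cannot afford to scan the other darts of $P$ to find them.

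We therefore keep a second cascade, the **watch cascade**, on the same leveled forest. Its items are the tree darts, together with one **proxy** at the port of each tree dart and each token. For a cluster $R$ with parent $P$, the proxies of darts with bag $R$ have level
$$w(R)=2\rho(P)+\sigma(P)+\sigma(R)-1.$$
This definition gives
$$\lambda(R)+\rho(P)-\rho(R)\le w(R)<\lambda(P),\qquad w(R)\ge\frac{\lambda(R)+\lambda(P)}2.\tag{1}$$

A non-root cluster $R$ is **refined** when it is replaced, among the children of $P$, by its **parts**. The parts are its sides in an uncovered split, or its children in a dissolve. We proceed as follows.

1. In a dissolve, raise the tree edges of $R$ to level $\lambda(P)$, leaving temporary copies of their darts at level $w(R)$. In a split, use temporary items at the ports of the deleted edge, as in the main cascade. Each part is now a $w(R)$-component.
2. Scan the level-$w(R)$ watch list of every part whose class is less than $\sigma(R)$. At most one part is left unscanned, so we learn the new bag of every proxy.
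3. Update the sampler of $P$. In a dissolve, Substitute the sampler of $R$ for the node of $R$. In a split, call Divide, unless one side holds none of these proxies. In that case, give that side a new isolated node and let the other inherit the old node.

In a covered split, $Z$ inherits the sampler node of $R$. In a discard, the only child inherits it. After each change to the hierarchy, we move the affected items to their prescribed levels, one level at a time.

**Putting It All Together.** Let $\phi$ be a small constant with $1/\phi$ an integer, fixed in Lemma B.4. Set
$$K=8/\phi,\qquad \tau_j=\tfrac{\phi}{4}\,(1-j^{-1/4}).$$
A **draw** from a side removes a uniformly random token of that side, if there is one, and tests whether its edge is crossing. The test finds the bag of the opposite dart by following parent pointers and then queries the sampler.

```
Algorithm 3: Search(R)
  scan the level-λ(R) main lists of both sides, one entry of each per step
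  after every K·h steps:
    make one draw from each side
    if a side has just yielded its j-th token, for some j in {2, 4, 8, ...},
       and at least τ_j · j of these j tokens were crossing:
      return one of the crossing edges found              // early
  when one list is exhausted, after Λ steps:
    C ← edges of R with exactly one dart in that list
    remove the tokens of all darts of C
    if |C| > φ·Λ: return one edge of C                    // dense
    else: return the set C                                // sparse
```

After a dense or sparse search, once the replacement is linked, the remaining darts of $C$ flip new coins. In a split, the fully scanned side gets a new cluster record and the other side keeps the old one. The scan supplies the new record's size and edges, and the bags of its tree darts supply its children. A side without tree darts consists of the child containing $u$ or $v$.

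All arbitrary choices are made without reference to the tokens. Thus the coins affect the hierarchy and the main cascade only through the results of draws.

**Analysis.** Appendix B shows that sparse searches and rebalancing do $O(U\log n)$ scanning and level changes on every execution. It then bounds the other searches in expectation, which gives Theorem 1.1.

## 5 Conclusion

Capacity forests maintain connectivity in general graphs within a constant factor of the optimal time for forests. This settles the amortized Las Vegas complexity of the problem. Natural next questions are whether the same bound can be achieved deterministically, in linear space, or with parallel batch updates.

## A Data Structure Details

### A.1 Proof of Theorem 4.1

**Representation.** Let $\operatorname{next}(p)$ be the port after $p$ at its vertex. If $p$ is a dart of a tree edge of level at most $r$, with opposite dart $\bar p$, set $\pi_r(p)=\operatorname{next}(\bar p)$. Otherwise, set $\pi_r(p)=\operatorname{next}(p)$. The cycles of $\pi_r$ are the Euler tours of the $r$-components, and the tour of $S$ has length $3|S|$.

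We keep sets $B_0,\dots,B_{L-1}$ of ports, called **bridges**, and put $B_{-1}=B_L=\emptyset$. Let $\mathcal L_r$ consist of $B_{r-1}\cup B_r$ and the ports carrying level-$r$ items. For each cycle of $\pi_r$, we store its members of $\mathcal L_r$ in a cyclic doubly linked list, with the tour distances between consecutive entries. Entries and their items point to each other. So do the entries of a bridge of $B_r$ in $\mathcal L_r$ and $\mathcal L_{r+1}$. This gives property 2.

The first invariant is as follows.

- **(C1)** $B_r$ contains the darts of all tree edges of level $r+1$, and at least one port of every $r$-component.

Hence $\pi_r$ and $\pi_{r+1}$ agree outside $B_r$. The **gap** of $b\in B_r$ is the maximal run of ports outside $B_r$ immediately before $b$. It is the same in both tours. Its **load** is the number of its ports in $\mathcal L_r\cup\mathcal L_{r+1}$. With $a=50$, we also maintain:

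- **(C2)** Every load is at most $16a$.
- **(C3)** The gap of $b$ has load at least $a$, unless removing $b$ would violate (C1).

**Operations.** To add a port of $\mathcal L_r$ to $B_r$, walk forward to the next bridge of $B_r$. Then walk the same distance backward in $\mathcal L_{r+1}$ and insert the port there if it is absent. This takes $O(1)$ time by (C2). A port of $\mathcal L_{r+1}$ is handled symmetrically.

An item moves between levels $r$ and $r+1$ by first adding its port to $B_r$. Creating an item at level 0 is immediate, since 0-components are single vertices. Copying and deleting items are also immediate.

To move a tree edge between levels $r$ and $r+1$, add both its darts to $B_r$ and $B_{r-1}$. Then exchange their successors and outgoing distances in $\mathcal L_r$. The exchange changes no gap, and (C1) holds because each affected component contains one of the darts. Links and cuts are done in the same way at level $L$, with $O(L)$ unit moves before or after.

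**Repairs.** Whenever a port enters or leaves a list or bridge set, or its tree edge changes level, we queue a check of the $O(1)$ gaps containing or bordering it. A check is a flag on a list entry, passed to a neighbor if the entry is removed. It walks the gap in $O(1+\text{load})$ time and repairs it if necessary.

If the load is $z>16a$, we add at most $z/(4a)$ bridges, so that the new gaps have loads in $[4a,8a]$. If (C3) fails, we remove the bridge. Consider the potential
$$\sum_{\text{gaps}}\max\{0,\text{load}-8a\}+(a+1)\sum_r|B_r|.$$
The first repair releases at least $z/2$. Each new bridge costs $a+1$ and raises at most one load at a neighboring level by one. The net decrease is therefore at least $z/2-(a+2)z/(4a)\ge z/6$. The second repair releases $a+1$ and adds at most $a$ to one load.

Thus repairs pay for their time and for the checks they create. Each unit operation adds $O(1)$ potential and $O(1)$ checks. This proves property 1.

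**List Lengths.** Fix an $r$-component $S$, and let $\mu$ be the sum in property 3. Let $n_j$, $b_j$ and $i_j$ count the members of $\mathcal L_j$, the members of $B_j$, and the level-$j$ items in $S$. Let $I_j$ count the items in $S$ with levels in $[\min\{j,r\},\max\{j,r\}+1]$. Then $\sum_j4^{-|j-r|}I_j=O(\mu)$.

Each bridge of $B_j$ in $S$ is of one of four kinds.

1. It is a dart of a tree edge of level $j+1$. There are at most $I_j$ of these.
2. It is the only bridge of its $j$-component. At most $1+I_j$ such components meet $S$.
3. Its gap contains a port outside $S$. The gap then enters $S$ along a tree edge with level in $(r,j]$. Gaps are disjoint, so there are at most $I_j$ of these.
4. Its gap lies in $S$ and has load at least $a$. There are at most $(n_j+n_{j+1})/a$ of these.

Therefore
$$b_j\le1+3I_j+(n_j+n_{j+1})/a,\qquad n_j\le i_j+b_{j-1}+b_j.$$
Multiply by $4^{-|j-r|}$ and sum over $j$, writing $\hat n$ and $\hat b$ for the weighted sums. We get $\hat b\le O(1+\mu)+5\hat n/a$ and $\hat n\le\mu+5\hat b$. Since $a=50$, it follows that $n_r\le\hat n=O(1+\mu)$. ∎

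### A.2 Proof of Theorem 4.2

**Representation.** We use link-cut trees. The **weight** of a node is the number of tokens in its virtual subtree. Each node stores its weight and the first and last nodes of its splay subtree.

Each dashed edge has a record holding the weight below it and the root of the corresponding splay tree. The top node of that solid path points to the record. Splaying or splicing below a dashed edge changes neither this weight nor this top node.

As in [3], a node groups its dashed children of positive weight into buckets by $\lfloor\log(\text{weight})\rfloor$. Each bucket is a resizable array with a stored total, and the node also stores the sum of the totals. A bit mask records which buckets have been initialized. Creating a node, or adding or removing a dashed child, then takes $O(1)$ amortized time. The usual link-cut bounds are preserved.

**Choosing a Token.** We descend from the virtual root, choosing each step in proportion to weight. To choose among dashed children of total weight $z$, we pick a random integer in $[1,z]$ and locate its bucket by scanning down from bucket $\lfloor\log z\rfloor$. We then use rejection sampling within the bucket. Reaching a child of weight $z'$ takes $O(1+\log(z/z'))$ expected time. The logarithms telescope, and accessing the chosen token pays for the length of the descent.

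**Divide.** Reroot at $v$ and make $v$ a one-node solid path. Every neighbor of $v$ is now the top of a dashed child path, so it can be moved in $O(1)$ time. Only $v$ and the new node change virtual size, so the potential grows by $O(\log M)$.

**Substitute.** Prepare $v$ in the same way and identify it with the default node. Root the $k$-node tree there, and rebuild it as follows. Use its heavy paths as solid paths. Give each node a mass equal to one plus the sizes of its light subtrees, and build each splay tree by recursive weighted medians. Then move $Q$ and recompute the weights bottom-up.

Let $s(u)$ count the rebuilt nodes in the virtual subtree of $u$. A solid step downward at least halves $s$, and so does any step that follows a dashed step. The nodes with $s(u)\in[2^j,2^{j+1})$ therefore form two antichains, each of size at most $k/2^j$. In particular, finding all medians by binary search takes $O(k)$ time.

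The final virtual sizes in an antichain sum to at most $M$. By concavity, the potential of the rebuilt nodes is
$$O\Big(\sum_{j\ge0}\frac{k}{2^j}\log\frac{eM2^j}{k}\Big)=O\big(k\log(2+M/k)\big).$$
No other node changes virtual size. ∎

## B Detailed Analysis

### B.1 Proof of Theorem 3.1

An internal cluster has $|R|\ge2$ and $m(R)\le3|R|/2<|R|^2$. An overfull cluster therefore has rank at least 2, so a sink never dissolves a leaf.

Dissolving preserves (I1), since it substitutes a tree for a node of a tree. In Algorithm 2, (I1) fails only at the current cluster. A split without crossing edges passes the failure to the parent or produces two roots, and linking a crossing edge removes the failure. Every operation preserves (I2) by construction. Rebalancing terminates because each step lowers the potential $\Psi$ of Lemma B.3 by at least $1/2$.

A cluster with $1\le m(R)\le2\operatorname{cap}(R)$ has rank at most $2h+1$. A lifted cluster has capacity above 4, so its rank is below $2h$. A cluster $Z$ has rank at most $\max\{\rho(R)+1,2h\}$. Hence no rank exceeds $2h+2$.

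Finally, by (I1), the tree edges inside each cluster form a spanning tree of it. Every edge lies inside a root, so the roots are the components. ∎

### B.2 Lengths of the Scanned Lists

Consider a dart $y$ at a vertex of a cluster $R$. We call $y$ **inner** or **outer** if its owner is a proper descendant or a proper ancestor of $R$, respectively. For an outer dart, define
$$\gamma(y,R)=2^{w(R)-\lambda(y)}.$$
For $X\subseteq R$, let $\gamma_R(X)$ be the sum of $\gamma(y,R)$ over the outer darts in $X$.

**Lemma B.1.**

(a) Suppose $R$ is being searched or dissolved, and $X$ is a union of its children with $|X|=x|R|$. Then
$$\sum_{\text{inner }y\text{ in }X}4^{\lambda(y)-\lambda(R)}=O(x^2\operatorname{cap}(R)).$$

(b) If no proper ancestor of $R$ is overfull, then
$$\sum_{\text{outer }y\text{ in }R}2^{\lambda(R)-\lambda(y)}=O(\operatorname{cap}(R)).$$

*Proof.* (a) Every proper descendant $J$ satisfies $m(J)\le2|R|^2/2^{\rho(J)}$. In a dissolve, this is because $J$ is not overfull. In a search, $J$ is all or part of a cluster inside $R$ that had the same rank and satisfied (I3) before the deletion.

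So a descendant of rank $\rho(R)-i$ has at most $4\cdot2^i\operatorname{cap}(R)$ darts. Each contributes at most $16^{-i}(2|J|/|R|)^4$. Descendants of equal rank are disjoint, so those in $X$ satisfy $\sum(|J|/|R|)^4\le x^4$. Now sum over $i\ge1$.

(b) An ancestor $A$ of rank $\rho(R)+i$ has at most $4(|A|/|R|)^22^{-i}\operatorname{cap}(R)$ darts. Each contributes at most $4^{-i}(2|R|/|A|)^2$. Again sum over $i\ge1$. ∎

We use the following notation for a split of $R$.

- $S$ is the side with fewer vertices, and $x=|S|/|R|\le1/2$.
- $t$ and $t'$ count the edges of $R$ inside $S$ and inside the other side.
- $c$ counts the crossing edges, and $k\le k_0$ is the increase in their rank. If $c=0$, we set $k=0$.
- $g=\gamma_R(S)$ if the split refines $R$, and $g=0$ otherwise.

Note that $\sigma(S)<\sigma(R)$, so a refinement always scans $S$.

**Lemma B.2.** There is an absolute constant $\kappa$ such that every sparse search satisfies
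$$\Lambda\le\kappa\big(1+t+c+x^2\operatorname{cap}(R)+4^{-k}g\big).\tag{2}$$
In a refinement of $R$, let $X$ be a part containing $d$ darts owned by $R$ and $q$ proxies with bag $R$. Its watch list has length
$$O\big(1+d+q+(|X|/|R|)^2\operatorname{cap}(R)+\gamma_R(X)\big).\tag{3}$$

*Proof.* The value $\Lambda$ is at most the length of the main list of $S$. By Theorem 4.1 and Lemma B.1(a), it suffices to bound $\sum4^{\lambda(R)-\lambda(y)}$ over the outer darts in $S$.

If $R$ is a root, this sum is empty. In a covered split, it is $O(\operatorname{cap}(Z))=O(c)$ by Lemma B.1(b) applied to $Z$. Otherwise $R$ is refined, and by (1) each term is $4^{\lambda(R)-w(R)}\gamma(y,R)^2\le4^{-k}\gamma(y,R)$. This proves (2).

For (3), apply Theorem 4.1 at level $w(R)$. The darts of $R$ and their proxies contribute $O(d)$. Inner darts and their proxies are covered by Lemma B.1(a). An outer tree dart $y$ contributes at most $\gamma(y,R)$, and the proxies with bag $R$ contribute $q$.

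Any remaining proxy belongs to an outer dart $y$ whose bag $J$ is a proper ancestor of $R$. By (1), its level is at least $(\lambda(y)+\lambda(J))/2\ge(\lambda(y)+w(R))/2$. So it also contributes at most $\gamma(y,R)$. ∎

### B.3 Amortizing Changes to the Hierarchy

The bounds in this section hold for every execution of $U$ updates. Define the following totals.

- $W$ sums $m(P)$ over sinks, $\operatorname{cap}(R)$ over lifts, and $x\operatorname{cap}(R)$ over splits, each measured before the step.
- $W'$ sums $t\log(1/x)+x\operatorname{cap}(R)$ over splits.
- $D$ sums the absolute changes in the ranks and classes of all edges. The dissolves and the rank decrement of a sink count separately.
- $H$ sums $\gamma_R(X)$ over the parts scanned in refinements.
- $Y$ sums $ck$ over splits.

**Lemma B.3.** Each of $W$, $W'$, $D$ and $H$ is $O(Uh+Y)$, with constants independent of $\phi$.

*Proof.* **Bounding $W$.** Use the nonnegative potential
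$$\Psi=\sum_{R\text{ internal}}\big(m(R)\rho(R)+\operatorname{cap}(R)\big).$$
An insertion adds $O(h)$. Removing an edge or discarding a cluster adds nothing.

In a sink, the edges of dissolved children end at their original rank. The original edges of $P$ lose one rank, and $\operatorname{cap}(P)$ doubles. The change is at most $\operatorname{cap}(P)-m(P)\le-m(P)/2$.

In either form of a lift, the change is at most $m(R)-\operatorname{cap}(R)/2\le-\operatorname{cap}(R)/4$.

In a split, the sides have total capacity $(x^2+(1-x)^2)\operatorname{cap}(R)\le(1-x)\operatorname{cap}(R)$. The crossing edges and $Z$ add at most $ck+c\le2ck$. Hence $W=O(Uh+Y)$.

**Bounding $W'$.** If $t\le2x^{3/2}\operatorname{cap}(R)$, then $t\log(1/x)=O(x\operatorname{cap}(R))$. Otherwise, $t>2x^{-1/2}\operatorname{cap}(S)$. Algorithm 1 never dissolves an overfull cluster, and each sink doubles its capacity. So $S$ sinks at least $\frac12\log(1/x)$ times during this update, each time owning at least $t$ edges. Distinct splits are charged to distinct sinks, so $W'=O(W)$.

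**Bounding $D$.** The children dissolved in a sink of $P$ are disjoint, have rank $\rho(P)-1$, and are not overfull. Summing over them gives
$$\sum\operatorname{cap}(R)\le2\operatorname{cap}(P)\le m(P),\qquad\sum m(R)\le2m(P).\tag{4}$$
Edge ranks decrease only in sinks, so their total decrease is at most $3W$. The total increase exceeds the total decrease by $O(h)$ per edge.

Call it a *transfer* when an edge changes owner in a dissolve or as a crossing edge. Every transfer raises the rank of the edge, so there are $O(W+Uh)$ transfers. Between transfers, the owner of an edge only shrinks. A split lowers the sum of $\log|\text{owner}|$ over its non-crossing edges by
$$t\log\frac1x+t'\log\frac1{1-x}\le t\log\frac1x+4x\operatorname{cap}(R).$$
Rounding to classes adds at most one per transfer or insertion. So classes decrease by $O(W'+W+Uh)$ in total, and they increase by at most $Uh$ more. Hence $D=O(W+Uh)$.

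**Bounding $H$.** Let $\Gamma$ be the sum of $\gamma(y,R)$ over all pairs in which $y$ is outer to $R$. For a fixed dart, the values $w(R)$ are distinct integers below $\lambda(y)$. Each dart therefore contributes at most 1 to $\Gamma$. In particular, darts that are inserted or change rank or class increase $\Gamma$ by $O(U+D)$ in total.

Now consider the other darts in each operation.

- In a refinement, the term $\gamma(y,R)$ is replaced by the term for the part $X$ containing $y$. This equals $2^{\sigma(X)-\sigma(R)}\gamma(y,R)$. Each scanned part therefore releases at least $\gamma_R(X)/2$.
- Lowering the rank or class of a cluster only lowers the values $w$ of its children. A discard only removes terms.
- Incrementing the rank of $R$ raises the terms for its children. No cluster is overfull during a lift, so the increase is $O(\operatorname{cap}(R))$ by Lemma B.1(b).
- In a covered split, $Z$ inherits the terms for $R$. The new terms for its two children total $O(\operatorname{cap}(Z))=O(c)$, by Lemma B.1(b).

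Since $\Gamma$ starts at zero and is nonnegative, $H=O(U+D+W+Y)$. ∎

**Lemma B.4.** For a sufficiently small constant $\phi$, we have $Y=O(Uh)$. Consequently, $W$, $W'$, $D$, $H$ and the total number of steps in sparse searches are all $O(Uh)$.

*Proof.* Put $\delta=6\kappa\phi$ and assume $\delta\le1$. A split with $c\ge1$ has $c\le\phi\Lambda$. Substituting (2) and moving the terms $1+c\le2c$ to the left gives
$$c\le\delta\max\{t,\ x^2\operatorname{cap}(R),\ 4^{-k}g\}.$$
If the last term is the maximum, then $ck\le\delta g$. Otherwise $c\le\delta z$, where $z=\max\{t,x^2\operatorname{cap}(R)\}$. We have $ck\le c\,(1+\log(1+\operatorname{cap}(R)/c))$, and the right side increases with $c$. Using $\log(1/x)\ge1$, we obtain
$$ck\le\delta z\Big(1+\log\Big(1+\frac1{\delta x^2}\Big)\Big)\le\varepsilon z\log\frac1x\le\varepsilon\Big(t\log\frac1x+x\operatorname{cap}(R)\Big),$$
where $\varepsilon=\delta(4+\log(1/\delta))$.

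Summing over splits gives $Y\le\varepsilon(W'+H)$. By Lemma B.3, this is at most $\varepsilon\kappa'(Uh+Y)$ for an absolute constant $\kappa'$. Choose $\phi$ so that $\varepsilon\kappa'\le1/2$. Then $Y\le Uh$.

Finally, each deletion makes $O(h)$ searches, so summing (2) bounds the sparse searches. ∎

### B.4 Analysis of the Searches

**Lemma B.5.** The total number $\Sigma$ of steps in all searches satisfies $\mathbb E[\Sigma]=O(Uh)$.

*Proof.* For the analysis, call each non-tree dart **live** or **dead**. A dart becomes live when it flips a coin. We view a draw as inspecting the live darts of $R$ on the chosen side in a fresh random order, up to and including the first token. Every inspected dart dies. This selects a uniformly random token, just as the real draw does.

Let the *history* consist of the updates and the inspections so far. The history determines the hierarchy, the main cascade and everything the adversary sees. It contains no information about uninspected coins. Conditioned on the history, the live darts are therefore tokens independently with probability $1/h$, and dead darts are not tokens.

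A draw kills at most $h$ darts in expectation, and there are at most $2\Sigma/(Kh)$ draws. Hence the expected number of deaths is at most $2\,\mathbb E[\Sigma]/K$.

Lemma B.4 covers sparse searches. An early or dense search needs a crossing edge, and at most one search per deletion has one. Fix the history at the start of such a search. This fixes $c$ and the length $\Lambda$ of the shorter list. Conditioned also on the number of tokens on a side, its successive tokens are a uniform sample without replacement from its live darts.

**Early searches.** Let $p$ be the crossing fraction among the live darts of one side, and let $p_j$ be that fraction among its first $j$ tokens. If this side stops the search at $j\ge4$, then $p_{j/2}<\tau_{j/2}$ and $p_j\ge\tau_j$. Since $\tau_j-\tau_{j/2}=\Omega(j^{-1/4})$, one of $p_{j/2}$ and $p_j$ differs from $p$ by $\Omega(j^{-1/4})$. This has probability $O(e^{-\Omega(\sqrt j)})$, whatever the value of $p$. The expected contribution of an early stop is thus
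$$O\Big(\sum_{j=2,4,8,\dots}jKh\,e^{-\Omega(\sqrt j)}\Big)=O(h).$$

**Dense searches.** Assume $c>\phi\Lambda$, and consider the $c$ crossing darts on the side with the shorter list.

First suppose at least half of them are dead at the start. If the scan completes, charge $2/\phi$ to each of these dead darts, which covers $\Lambda$. Each then flips a new coin or becomes a tree dart, so each death is charged at most once. The expected total charge over all searches is at most
$$\frac2\phi\cdot\frac{2\,\mathbb E[\Sigma]}K=\frac{\mathbb E[\Sigma]}2.$$

Otherwise, this side has more than $\phi\Lambda/2$ live crossing darts, among at most $\Lambda$ live darts. So $p\ge\phi/2$. We may assume $\Lambda>2Kh$, since a shorter search costs $O(h)$. Let $j$ be the largest power of two with $jKh<\Lambda$.

The number of tokens on this side is binomial with mean at least $4j$. By a Chernoff bound, it is below $j$ with probability $e^{-\Omega(j)}$. Given at least $j$ tokens, the event $p_j<\tau_j\le\phi/4$ has probability $O(e^{-\Omega(j)})$. The scan completes only in one of these two events. Its expected contribution is therefore $O(jKh\,e^{-\Omega(j)})=O(h)$.

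Altogether, $\mathbb E[\Sigma]\le O(Uh)+\mathbb E[\Sigma]/2$. Since $\Sigma$ is bounded, the lemma follows. ∎

### B.5 Proof of Theorem 1.1

Theorem 3.1 gives correctness and the query bound. Each update cuts at most one forest edge and links at most one. It remains to add up the running time.

**Searches and tokens.** Scans, draws and the new records made by splits take $O(Uh+\Sigma)$ amortized expected time. There are at most $2U+2\Sigma$ coin flips, so the expected number of tokens created is $O(U)$. At most $2U$ tree darts are created, so the expected number of proxies is also $O(U)$. Creating or removing a token or proxy takes $O(h)$ amortized time.

**Level changes.** Moving darts costs $O(D)$. The level of a proxy changes either with the rank or class of its edge, which costs $O(D)$ in total, or with the class of its bag.

The vertex set of a proxy's bag never grows. Splitting or dissolving the bag can only shrink it, and a discard or a covered split preserves it. A split or dissolve of the owner leaves the bags of non-crossing darts unchanged. Crossing darts lose their tokens before they are transferred.

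Changes in the bag's class therefore cost $O(h)$ per proxy. Every proxy found in a refinement has its bag's class lowered. So the same bound pays for the term $q$ in (3) and the terms $|Q|$ in Theorem 4.2.

**Rebalancing.** Only clusters on the root paths of the two updated endpoints can violate (I3). We sink these bottom-up and then lift, sinking a parent at once if a lift makes it overfull. Finding the steps costs $O(h)$ per update and $O(1)$ per step. By (4), visiting the edges and children of the clusters involved costs $O(W)$.

**Refinement scans.** The terms $\gamma_R(X)$ in (3) sum to $H$. In a dissolve, the terms not yet accounted for sum to $O(m(R)+\operatorname{cap}(R))$, which totals $O(W)$.

In a split, these terms are $O(1+t+c+x\operatorname{cap}(R))$ for $S$. The other side is scanned only if its class drops, in which case its $t'$ edges are counted in $D$. Its terms are $O(1+t+c+t')$, because (I3) gives $\operatorname{cap}(R)\le4(1+t+c+t')$. The total over all splits is $O(Uh+W'+Y+D)$.

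**Divide.** A call on the sampler of $P$ has overhead $O(1+\log m(P))$, and it is made only if both sides hold a dart of $P$. Except for at most two calls per deletion, $P$ is next split with no crossing edges. That split has $t\ge1$, so
$$\log m(P)\le1+\log\frac1x+\log\big(x\operatorname{cap}(P)\big)\le1+t\log\frac1x+x\operatorname{cap}(P).$$
These calls cost $O(Uh+W')$ in total.

**Substitute.** Dissolving $R$ into $P$ has overhead $O(m(R)\log(2+m(P)/m(R)))$. Put $z=|R|/|P|$.

In a sink, let $m_0$ be the initial value of $m(P)$. Then $m(R)\le2z^2m_0$, and $m(P)\le3m_0$ throughout by (4). The overhead is $O(m_0z^2\log(2/z))=O(m_0z)$, which sums to $O(m_0)$ over the children.

In a lift, $m(P)\le2\operatorname{cap}(P)=\operatorname{cap}(R)/z^2$. The overhead is therefore
$$O\big(\operatorname{cap}(R)+m(R)\log(1/z)\big)=O\big(\operatorname{cap}(R)+m(R)(\sigma(P)-\sigma(R))\big).$$
So all calls to Substitute have total overhead $O(W+D)$.

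**Remaining work.** Each update looks up its edge in a balanced search tree, makes $O(1)$ further links and cuts, and raises $O(1)$ temporary items through $O(h)$ levels. This costs $O(h)$ amortized time.

By Lemmas B.4 and B.5, the expected total time is $O(Uh)=O(U\log n)$. ∎
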